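\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\fuk}{\mathcal{F}uk}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1:} \emph{#2}}

\begin{document}

\title{Lefschetz fibrations and the $K$-theory of Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

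\begin{abstract}
We show that Weinstein handles can be attached to any Weinstein domain $M^{2n}$ so that the algebraic $K$-theory of the Fukaya category of closed exact Lagrangians is computed, through an Atiyah--Hirzebruch spectral sequence, by the homology of the manifold and the $K$-theory of the coefficients. This describes the stable kernel of the Biran--Cornea morphism from Lagrangian cobordism to $K_0$: it has finite index among the null-homologous classes, and contains all those formed by Lagrangians of Maslov class zero. For Fermat Milnor fibers of complex dimension $n$ and degree tending to infinity, the Grothendieck group of the split-closed Fukaya category over a field $k$, modulo vanishing cycles, is Quillen's group $K_n(k)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
The Grothendieck group of the derived Fukaya category $D\fuk(M)$ records how the closed Lagrangian submanifolds of $M^{2n}$ can be built from one another by exact triangles. Dehn twists and Lagrangian cobordisms both produce such triangles, and Biran and Cornea \cite{BC2} showed that the two constructions are instances of one decomposition theorem in Lefschetz fibrations. For exact Lagrangians their theory gives morphisms
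$$\Omega^{ex}_{Lag}(M)\xrightarrow{\ \Theta\ }K_0D\fuk(M)\longrightarrow H_n(M;\Z_2),$$
where the first group is the Lagrangian cobordism group. The morphism $\Theta$ is onto, and they point out that its kernel is not understood. To know this kernel is to know all the relations that hold among Lagrangians in $K_0$.

These relations have been found for surfaces \cite{Ab,Ha} and in some cases where a mirror is available \cite{MB}. For a fixed $M$ they need not reflect topology, because $M$ may contain too few closed Lagrangians to mediate them. For instance, the two spin structures on the zero section of $T^*S^1$ give orthogonal objects over any field of characteristic $\neq2$. These objects are homologous, but they are linearly independent in $K_0$.

If $M$ is a Weinstein domain, more Lagrangians can be supplied by attaching Weinstein handles. This changes neither the Floer theory of the Lagrangians in $M$ nor the relations among their homology classes. We show that once enough handles are attached, the $K$-theory of the Fukaya category is governed by topology, in every degree and every dimension.

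\subsection{Main result}\label{sb:main}
The objects of $\fuk(M)$ are closed exact Lagrangians. We fix a field $k$ and treat two settings at once.
\begin{itemize}
\item In the \emph{graded} setting the canonical bundle of $M$ is trivialized. Lagrangians carry gradings, and spin structures if $\operatorname{char}k\neq2$. We put $R=k$.
\item In the \emph{ungraded} setting, which is that of \cite{BC1,BC2}, we have $k=\Z_2$ and there is no condition on $c_1(M)$ or on the Lagrangians. We view ungraded complexes as $1$-periodic ones and put $R=k[u^{\pm1}]$, with $u$ of homological degree $1$.
\end{itemize}
We write $D^\pi\fuk$ for the split-closure of $D\fuk$, and $K_i$, $i\in\Z$, for non-connective algebraic $K$-theory. The group $K_0D\fuk$ is a subgroup of $K_0D^\pi\fuk$. An \emph{enlargement} of $M$ is an increasing union of Weinstein domains, starting with $M$, each obtained from the preceding one by attaching handles. Any relation in $K_0$ of an enlargement already holds after finitely many handles are attached.

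\begin{mainthm}\label{t:main}
Every Weinstein domain $M$ of dimension $2n\geq2$ has an enlargement $M_\infty$ with the following properties.
\begin{itemize}
\item[i.] $D^\pi\fuk(M_\infty)$ is split-generated by Lagrangian spheres $S_\alpha$, and
$$H_*(M_\infty;\Z)=H_*(M;\Z)\oplus\bigoplus_\alpha\Z[S_\alpha].$$
\item[ii.] There is a spectral sequence, concentrated in the columns $0\le p\le n$,
$$E^2_{p,q}=H_p\big(M_\infty;K_q(R)\big)\ \Longrightarrow\ K_{p+q-n}\,D^\pi\fuk(M_\infty).$$
\item[iii.] The edge morphism $K_0D^\pi\fuk(M_\infty)\to H_n(M_\infty;K_0(R))$ takes each Lagrangian to its homology class.
\end{itemize}
The manifold $M_\infty$ can be chosen independently of the field and of the setting.
\end{mainthm}

Here $K_0(R)$ is $\Z$ in the graded setting and $\Z_2$ in the ungraded one. Thus, beyond the homology class, the only invariants of a class in $K_0$ that survive in $M_\infty$ lie in subquotients of the groups $H_{n-q}(M;K_q(R))$, $1\leq q\leq n$.

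\subsection{Some consequences}
The first consequence concerns the kernel of $\Theta$. Denote by $\Theta_\infty:\Omega^{ex}_{Lag}(M)\to K_0D\fuk(M_\infty)$ the composition of $\Theta$ with the map induced by inclusion. As in \cite{BC2}, we do not add idempotent summands here.

\begin{maincor}\label{c:theta}
Let $M$ be a Weinstein domain and work in the ungraded setting.
\begin{itemize}
\item[i.] $\ker\Theta_\infty$ is a subgroup of finite index in the kernel of $\Omega^{ex}_{Lag}(M)\to H_n(M;\Z_2)$.
\item[ii.] Let $L_1,\dots,L_s\subset M$ be closed exact Lagrangians whose Maslov classes vanish for one trivialization of the canonical bundle. Then $\Theta(L_1+\dots+L_s)=0$ in some Weinstein domain obtained from $M$ by attaching handles if and only if $[L_1]+\dots+[L_s]=0$ in $H_n(M;\Z_2)$.
\end{itemize}
\end{maincor}

The remaining statements are in the graded setting.

\begin{maincor}\label{c:char}
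Assume that $k$ has characteristic $\ell>0$. Then for all $i\in\Z$
$$K_iD^\pi\fuk(M_\infty)\otimes\Q\ \cong\ \bigoplus_qH_{n+i-q}(M_\infty;\Q)\otimes K_q(k).$$
If $k$ is finite, the kernel and cokernel of $K_0D^\pi\fuk(M_\infty)\to H_n(M_\infty;\Z)$ are finite, of order prime to $\ell$.
\end{maincor}

In two families of examples we obtain an integral answer over every field. The first is the union $F^n_\infty$ of the Milnor fibers $F^n_d=\{z_0^d+\dots+z_n^d=1\}$, $n\geq1$, along the embeddings described in \S\ref{sb:milnor}.

\begin{maincor}\label{c:milnor}
For all $i\in\Z$ we have $K_iD^\pi\fuk(F^n_\infty)\cong\big(H_n(F^n_\infty)\otimes K_i(k)\big)\oplus K_{n+i}(k)$. In particular,
$$K_0D^\pi\fuk(F^n_\infty)\big/\langle\text{vanishing cycles}\rangle\ \cong\ K_n(k).$$
An object of $D^\pi\fuk(F_d^n)$ is an iterated cone of vanishing cycles in some $F^n_{d'}$ if and only if its class in $K_n(k)$ vanishes.
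\end{maincor}

For example, the obstruction group is zero when $k$ is finite and $n$ is even. The second family shows that the higher $K$-groups are seen by actual Lagrangians with local systems, and not only by formal summands. Let $\K$ be the $K$-theory spectrum of $k$. A finite rank local system $\rho$ on $Q$ defines a class $[\rho]$ in the generalized cohomology group $\K^0(Q)$.

\begin{maincor}\label{c:asph}
Let $Q$ be a closed connected aspherical spin manifold of dimension $n\geq2$ and let $M=D^*Q$. There is an isomorphism
$$\K^0(Q)\oplus\bigoplus_\alpha\Z[S_\alpha]\ \cong\ K_0D^\pi\fuk(M_\infty)$$
that takes $[\rho]$ to the class of the zero section equipped with $\rho$.
\end{maincor}

We do not compute the group $\Omega^{ex}_{Lag}(M)$ itself, and we do not determine the higher differentials of the spectral sequence for general $M$ and $k$.

\subsection{Relation to previous work}
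For the wrapped category, which is generated by non-compact disks, Lazarev \cite{La} proved that $K_0$ is a quotient of $H^n(M)$, and Bosshard \cite{Bo} identified $H^n(M)$ with the corresponding cobordism group. The category of closed Lagrangians has no such generators in general. For surfaces, Abouzaid \cite{Ab} computed $K_0$ using Dehn twists, and Haug \cite{Ha} showed that a version of $\Theta$ is an isomorphism for the torus. Sheridan and Smith \cite{SS} relate these groups to Chow groups of a mirror. Treumann \cite{Tr} discusses conjectures comparing the $K$-theory of a Fukaya category with the complex $K$-theory of the manifold. We know of no earlier description of the $K$-theory of closed Lagrangians that applies to arbitrary Weinstein domains, even stably.

All the Floer theory that we use is due to Seidel \cite{Se1}. This includes the device of doubling a Lefschetz fibration and displacing a Lagrangian by Dehn twists in matching spheres. The same device appears in \cite{FSS}, and a version of it for cobordisms drives the decomposition theorem of \cite{BC2}. Lemma~\ref{l:dec} is a form of these decompositions. Fibrations with finitely many repetitions of their vanishing cycles were studied by Seidel \cite{Se2} and by Futaki and Ueda \cite{FU}, who describe matching spheres as cones using \cite[Proposition 18.21]{Se1}. That proposition assumes $\operatorname{char}k\neq2$, so we give a direct argument for what we need. The idea of recovering a category by localizing a directed one is due to Abouzaid and Seidel, see \cite{GPS}. Complexes of categories associated to iterated Lefschetz fibrations are considered in \cite{CDW}.

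The new point is that infinite repetition makes such a complex \emph{exact}, so that it resolves the Fukaya category. In algebra, descriptions of $K_n$ by Grothendieck groups occur in \cite{DW,Gr}, and Corollary~\ref{c:milnor} is a symplectic counterpart of these.

\subsection{Outline of the paper}
In \S\ref{s:lef} we associate to a fiber $P$ and a family of spheres in it a Lefschetz fibration $E$ in which each sphere occurs infinitely often as a vanishing cycle. In \S\ref{s:fuk} we recall the results from Floer theory and $K$-theory that are used later. The core of the paper is \S\ref{s:loc}. We prove there that the directed category of $E$, modulo the closed Lagrangians of $E$, is the category generated by the given spheres in $P$. The $K$-theory of a directed category consists of one copy of $K(R)$ for each thimble, and Theorem~\ref{t:main} follows by induction on the dimension. Corollaries~\ref{c:theta} and~\ref{c:char} are proved in \S\ref{s:cons}, and the other two in \S\ref{s:ex}.

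\section{Lefschetz fibrations}\label{s:lef}

\subsection{Basic definitions}\label{sb:basic}
Weinstein domains are compact, possibly disconnected, and are considered up to Weinstein homotopy. This is harmless, since a homotopy induces an exact symplectomorphism of completions, and the Liouville flow moves closed exact Lagrangians back into the domain. A \emph{Weinstein manifold} will mean an enlargement $P=\bigcup_{r\geq1}P_r$ of a Weinstein domain $P_1$. In dimension zero this is a countable set.

A \emph{sphere} in $P$ is a parametrized exact Lagrangian sphere. In the graded setting we require it to be graded. In that setting a circle carries the bounding spin structure, and the two points of a $0$-sphere have gradings of opposite parity.

Given spheres $V_1,\dots,V_m$ in a Weinstein domain $P_1$ of dimension $2n-2$, there is an exact Lefschetz fibration over the disk with fiber $P_1$ and with these vanishing cycles \cite[(16e)]{Se1}. Its total space $|P_1;V_1,\dots,V_m|$ is the Weinstein domain obtained from $P_1\times D^2$ by attaching one $n$-handle for each $V_i$. Attaching handles to the fiber, or inserting more spheres anywhere in the list, has the effect of attaching handles to the total space.

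\begin{thm}[Giroux--Pardon {\cite[Theorem 1.10]{GP}}]\label{t:GP}
Every Weinstein domain of positive dimension is Weinstein homotopic to one of the form $|P_1;V_1,\dots,V_m|$.
\end{thm}

In the graded setting, the gradings of $P_1$ and of the $V_i$ determine a trivialization of the canonical bundle of the total space, for which the grading of each $V_i$ extends over its thimble. Every trivialization arises in this way, up to homotopy: restrict it to the fiber and grade the thimbles.

\subsection{Periodic fibrations and their doubles}\label{sb:per}
Let $P$ be a Weinstein manifold of dimension $2n-2\geq0$. Let $(V_b)_{b\in B}$ be spheres in $P$, indexed by a countable totally ordered set. Put $I=\N\times B$, where $\N=\{1,2,\dots\}$, and order it lexicographically, comparing first the entries in $\N$. For $i=(a,b)$ put $V_i=V_b$ and $i^+=(a+1,b)$. We will use the following property:
\begin{equation}\label{eq:cof}
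\text{for every $i$, the sequence $i<i^+<i^{++}<\cdots$ is cofinal in $I$.}
\end{equation}

In the open right half-plane choose disjoint open sectors with vertex $0$, one for each $i\in I$, arranged clockwise in the order of $I$. Choose a point $c_i$ in the $i$-th sector, so that each bounded set contains only finitely many of the $c_i$. Start from $\C\times P$. Over thin neighborhoods of the two rays $\pm\{sc_i:s\geq1\}$, insert the standard model of a Lefschetz singularity with vanishing cycle $V_i$. This is a locally finite modification, and we perform it symmetrically. The result is an exact Lefschetz fibration
$$\pi:\widetilde E\to\C$$
with critical values $\pm c_i$. It is a product away from the chosen neighborhoods, in particular near the imaginary axis. It has an involution $\sigma$ that covers $z\mapsto-z$, fixes $P=\pi^{-1}(0)$ and preserves the primitive of the symplectic form.

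\begin{dfn}
The \emph{periodic fibration} associated to $(P,B)$ is $E=\pi^{-1}\{\operatorname{Re}z>0\}$. We call $\widetilde E$ its \emph{double}.
\end{dfn}

Let $t>0$ be different from all the $|c_i|$. Denote by $D_t$ the disk of radius $t$, by $D_t^+$ its open right half, and put $I_t=\{i:|c_i|<t\}$. Restrict the base to $D_t^+$, and the fiber to a domain $P_r$ that contains the $V_i$, $i\in I_t$. Up to deformation this gives $|P_r;(V_i)_{i\in I_t}|$, and the corresponding part of $\widetilde E$ over $D_t$ is its double branched cover in the sense of \cite[(18a)]{Se1}. Hence $E$ is a Weinstein manifold. By \S\ref{sb:basic}, it is an enlargement of $|P_r;(V_i)_{i\in F}|$ for every finite $F\subset I$ whose spheres lie in $P_r$.

\subsection{Matching spheres}\label{sb:match}
Let $\gamma$ be a vanishing path from $c_i$ to $0$ such that $\gamma\cup(-\gamma)$ is smoothly embedded. The thimble over $\gamma$ and its image under $\sigma$ form a sphere $\Delta_\gamma\subset\widetilde E$. An isotopy of such paths induces an exact isotopy of these spheres. We will need three families of spheres.
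\begin{itemize}
\item[(I)] Let $T_i$ be the thimble over the segment $[0,c_i]$ and let $\Delta_i=T_i\cup\sigma T_i$. Up to homotopy, $E$ is obtained from $P$ by attaching the $n$-cells $T_i$.
\item[(II)] For $i\in I_t$, consider the path that runs from $c_i$ radially outwards to $\partial D_t$, then clockwise along $\partial D_t$ to the imaginary axis, and then along this axis to $0$. Denote the associated sphere by $\Delta_i^t$.
\item[(III)] Consider the path that runs from $c_i$ radially inwards almost to $0$, then along a small circular arc in the right half-plane, and then radially outwards to $c_{i^+}$. Since $V_i=V_{i^+}$, there is a matching sphere $\Sigma_i\subset E$ over this path.
\end{itemize}
For $n=1$ these circles are exact, and gradable in the graded setting, because their two halves come from identical local models.

\begin{prop}[Seidel {\cite[(18a)]{Se1}}]\label{p:PL}
Write $I_t=\{1<\dots<m\}$ and let $\tau_l$ be the Dehn twist along $\Delta_l$.
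\begin{itemize}
\item[i.] $\tau_m^{-1}\cdots\tau_{l+1}^{-1}(\Delta_l)$ is exact isotopic to $\Delta_l^t$.
\item[ii.] If $L$ is a closed exact Lagrangian lying over $D_t^+$, then $\tau_1\cdots\tau_m(L)$ is exact isotopic to $\sigma(L)$.
\end{itemize}
\end{prop}

Both statements express the fact that the double is a fiber of the suspended fibration, in which $\Delta_\gamma$ is the vanishing cycle along $\gamma$ (see \cite[Lemma 18.2]{Se1} and \cite[\S6]{Se2}). Point i describes a sequence of Hurwitz moves, and point ii says that the total monodromy exchanges the two sheets. For $n=1$ they reduce to the classical fact that half twists lift to Dehn twists.

\section{Fukaya categories}\label{s:fuk}

\subsection{The Fukaya category of a Weinstein manifold}
We follow the conventions of \cite{Se1}. By the maximum principle, the polygons with boundary on finitely many closed Lagrangians are confined to a finite stage of the manifold. Thus $\fuk(P)$ is the union of its full subcategories $\fuk(P_r)$, and $\fuk(E)$ is a full subcategory of $\fuk(\widetilde E)$. If $\dim P=0$, then $\fuk(P)$ is generated by the points of $P$, which are mutually orthogonal and have endomorphism ring $R$.

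We replace $A_\infty$-categories by quasi-isomorphic dg-categories when convenient, and derived categories are always taken with their dg-enhancements. The symbol $\Hom$ denotes the graded space of morphisms in the derived category.

\begin{thm}[Seidel {\cite[Corollary 17.17]{Se1}}]\label{t:triangle}
For a sphere $S$ and an object $L$, the Dehn twist $\tau_SL$ is isomorphic to the cone of the evaluation map $HF(S,L)\otimes S\to L$.
\end{thm}

This holds over any field. See \cite{Ke} for the ungraded form.

\subsection{The directed category}\label{sb:dir}
Given objects $(X_i)_{i\in I}$ of a dg-category, their \emph{directed subcategory} keeps the morphisms $X_i\to X_j$ for $i<j$, keeps only $R\cdot\mathrm{id}$ for $i=j$, and has no morphisms for $i>j$. Let $\A$ be the directed subcategory of $\fuk(\widetilde E)$ on the $\Delta_i$.

\begin{prop}\label{p:dir}
$\A$ is quasi-isomorphic to the directed subcategory of $\fuk(P)$ on the $V_i$.
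\end{prop}

\begin{proof}
This is the computation in \cite[(18e)]{Se1}. We recall it to show that it applies to all of $I$ at once and in every characteristic.

Put the $V_i$ in general position by small Hamiltonian isotopies, and perturb the $\Delta_i$ accordingly, keeping their projections in their sectors. The $\Delta_i$ then meet only in the central fiber, and near it $\Delta_i$ is the product of a line with $V_i$. So the two directed categories have the same generators, and neither requires a further Hamiltonian perturbation.

Use almost complex structures that make $\pi$ holomorphic and are split near the central fiber. The projection of a polygon has all its corners at $0$. By the open mapping theorem it avoids the unbounded components of the complement of the projected boundary conditions. These components are dense near $0$, so the projection is constant. For an increasing sequence of indices the lines turn clockwise, through a total angle less than $180^\circ$, and therefore the linearized operator in the base direction is invertible. It follows that the moduli spaces in $\widetilde E$ and in $P$ coincide, together with their regularity and their orientations.
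\end{proof}

We obtain exact functors
$$\iota:D^\pi\A\to D^\pi\fuk(\widetilde E),\quad\iota\Delta_i=\Delta_i,\qquad\quad\partial:D^\pi\A\to D^\pi\fuk(P),\quad\partial\Delta_i=V_i.$$
Suppose that $X$ is split-generated by the $\Delta_i$ with $i\in F$, that $Y$ is split-generated by those with $i\in F'$, and that every element of $F$ is smaller than every element of $F'$. By the definition of a directed subcategory, the two functors then induce isomorphisms
\begin{equation}\label{eq:star}
\Hom(\iota X,\iota Y)\ \cong\ \Hom_\A(X,Y)\ \cong\ \Hom(\partial X,\partial Y).
\end{equation}
For $L\in\fuk(\widetilde E)$ let $\iota^*L$ be the restriction to $\A$ of the Yoneda module of $L$. It satisfies the adjunction $\Hom_\A(X,\iota^*L)=\Hom(\iota X,L)$.

\subsection{Algebraic $K$-theory}\label{sb:K}
A sequence $\mathcal C'\to\mathcal C\to\mathcal C''$ of split-closed derived categories is called \emph{exact} if the first functor is fully faithful, the composition is zero, and the induced functor $\mathcal C/\mathcal C'\to\mathcal C''$ is fully faithful with split-generating image. We use the following standard facts.
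\begin{itemize}
\item[(K1)] The non-connective $K$-theory spectrum takes exact sequences to cofiber sequences and commutes with increasing unions. It is additive on exact triangles of functors. On split-closed categories its $\pi_0$ is the Grothendieck group \cite{Sch,BGT1}. It is compatible with tensor products, that is, lax symmetric monoidal \cite{BGT2}.
\item[(K2)] If a strictly full triangulated subcategory $\mathcal D\subset\mathcal C$ split-generates $\mathcal C$, then $K_0\mathcal D\to K_0\mathcal C$ is injective. An object lies in $\mathcal D$ if and only if its class lies in $K_0\mathcal D$ \cite[\S2]{Th}.
\item[(K3)] For a finite field with $s$ elements and $j\geq1$, one has $K_{2j}=0$ and $K_{2j-1}\cong\Z/(s^j-1)$ \cite{Qu}.
\end{itemize}
By (K1), the functors $C\mapsto C\otimes\Delta_i$ induce an equivalence
\begin{equation}\label{eq:KA}
\bigvee_{i\in I}K(R)\ \simeq\ K(D^\pi\A).
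\end{equation}
In the ungraded setting the shift is isomorphic to the identity, so all $K$-groups are killed by $2$.

\section{The localization sequence}\label{s:loc}

\subsection{Statement of the result}
Let $E$ be the periodic fibration associated to $(P,B)$. Denote by $\langle V_b\rangle\subset D^\pi\fuk(P)$ the subcategory split-generated by the $V_b$.

\begin{thm}\label{t:loc}
The spheres $\Sigma_i$ split-generate $D^\pi\fuk(E)$, and there is an exact sequence
$$D^\pi\fuk(E)\xrightarrow{\ \iota^*\ }D^\pi\A\xrightarrow{\ \partial\ }\langle V_b\rangle.$$
\end{thm}

\subsection{Decomposing closed Lagrangians}

\begin{lem}\label{l:dec}
Let $L$ be an object of $\fuk(E)$ lying over $D_t^+$. Write $I_t=\{1<\dots<m\}$ and put $C_l=HF(\Delta_l,\tau_{l+1}\cdots\tau_mL)\cong HF(\Delta_l^t,L)$.
\begin{itemize}
\item[i.] There are objects $0=N_m,N_{m-1},\dots,N_0\cong\iota^*L$ of $D^\pi\A$ and exact triangles
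$$N_l\to N_{l-1}\to C_l\otimes\Delta_l\to N_l[1].$$
\item[ii.] The cone of the counit $\iota\iota^*L\to L$ is isomorphic to $\sigma(L)$, with a suitable grading and spin structure.
\item[iii.] In $H_n(E,P;K_0(R))$ we have $[L]=\sum_l\chi(C_l)[T_l]$.
\end{itemize}
\end{lem}

\begin{proof}
The two descriptions of $C_l$ agree by Proposition~\ref{p:PL}.i. Put $L_l=\tau_{l+1}\cdots\tau_mL$, so that $L_m=L$.

\step{1}{The indices in $I_t$.} By descending induction we construct $N_l$, generated by $\Delta_{l+1},\dots,\Delta_m$, and an exact triangle $\iota N_l\to L\to L_l$, such that the induced map
\begin{equation}\label{eq:rep}
\Hom_\A(\Delta_j,N_l)\to HF(\Delta_j,L)
\end{equation}
is an isomorphism for $j=l+1,\dots,m$. We start with $N_m=0$.

Assume that $N_l$ is given. Compose the evaluation $C_l\otimes\Delta_l\to L_l$ with $L_l\to\iota N_l[1]$. By \eqref{eq:star} the result comes from a morphism in $D^\pi\A$, and we define $N_{l-1}$ by completing this morphism to a triangle as in i. The octahedral axiom gives a morphism of exact triangles
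$$\begin{array}{ccccc}
\iota N_l&\longrightarrow&\iota N_{l-1}&\longrightarrow&C_l\otimes\Delta_l\\
\|&&\downarrow&&\downarrow\\
\iota N_l&\longrightarrow&L&\longrightarrow&L_l
\end{array}$$
in which the two vertical arrows have isomorphic cones. By Theorem~\ref{t:triangle} this cone is $L_{l-1}$.

It remains to check \eqref{eq:rep} for $N_{l-1}$. For $j>l$ nothing changes, since $\Hom_\A(\Delta_j,\Delta_l)=0$. For $j=l$ we use the five lemma. The map $\Hom_\A(\Delta_l,N_l)\to\Hom(\Delta_l,\iota N_l)$ is an isomorphism by \eqref{eq:star}, and $\Hom_\A(\Delta_l,C_l\otimes\Delta_l)=C_l\to HF(\Delta_l,L_l)$ is the identity. This completes the induction.

\step{2}{The other indices.} By adjunction we have a map $f:N_0\to\iota^*L$. It induces an isomorphism on $\Hom_\A(\Delta_j,-)$ for $j\in I_t$, and we claim that it does so for every $j\in I$.

Choose $t'>t$ with $j\in I_{t'}$, and let $f':N_0'\to\iota^*L$ be the result of Step 1 for $t'$. If $l\in I_{t'}\setminus I_t$, then the projection of $\Delta_l^{t'}$ avoids $D_t^+$, so $HF(\Delta_l^{t'},L)=0$. Therefore $N_0'$, like $N_0$, is generated by the $\Delta_i$ with $i\in I_t$. It follows that $f'=f\circ g$ for some $g:N_0'\to N_0$. The map $g$ induces an isomorphism on $\Hom_\A(\Delta_i,-)$ for $i\in I_t$, so it is an isomorphism. The claim for $f$ now follows from the one for $f'$.

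Thus $f$ is an isomorphism, which proves i. The cone of the counit is then $L_0$, and ii follows from Proposition~\ref{p:PL}.ii.

\step{3}{Homology classes.} In the graded setting we orient Lagrangians by their gradings. The classical Picard--Lefschetz formula reads $[L_{l-1}]=[L_l]-\chi(C_l)[\Delta_l]$. Summing over $l$ gives $[L]=[L_0]+\sum_l\chi(C_l)[\Delta_l]$ in the homology of $\widetilde E$. Now pass to homology relative to $\pi^{-1}\{\operatorname{Re}z\leq0\}$, which is that of the pair $(E,P)$. There $[L_0]$ vanishes and $[\Delta_l]$ becomes $[T_l]$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:loc}}
By Lemma~\ref{l:dec}.i, the functor $\iota^*$ takes $D^\pi\fuk(E)$ to $D^\pi\A$.

\step{1}{$\iota^*$ is fully faithful.} Let $L,L'\in\fuk(E)$. Under adjunction, the map $HF(L,L')\to\Hom_\A(\iota^*L,\iota^*L')$ becomes the map $HF(L,L')\to\Hom(\iota\iota^*L,L')$ induced by the counit. This is an isomorphism by Lemma~\ref{l:dec}.ii, because $\sigma(L)$ and $L'$ are disjoint.

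\step{2}{$\partial\circ\iota^*=0$.} Let $L$ lie over $D_t^+$, and let $j$ be larger than every element of $I_t$. No critical value in $D_t^+$ lies clockwise from $[0,c_j]$. Hence the part of this segment inside $D_t$ can be pushed clockwise onto $\partial D_t^+$. After this isotopy $\Delta_j$ is disjoint from both $L$ and $\sigma(L)$. By \eqref{eq:star} and Lemma~\ref{l:dec},
$$\Hom(\partial\iota^*L,V_j)\cong\Hom(\iota\iota^*L,\Delta_j)=0.$$
By \eqref{eq:cof}, every $V_b$ equals $V_j$ for some such $j$. Since $\partial\iota^*L$ lies in $\langle V_b\rangle$, it is zero.

\step{3}{The matching spheres.} Apply Lemma~\ref{l:dec} to $L=\Sigma_i$. The sphere $\Delta_l^t$ is disjoint from $\Sigma_i$ unless $l=i$ or $l=i^+$. In these two cases the spheres meet transversely in a single point, the critical point over $c_l$. So, up to shift, $\iota^*\Sigma_i$ is the cone of a morphism $e_i:\Delta_i\to\Delta_{i^+}[d]$.

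By Step 2, $\partial e_i:V_i\to V_i[d]$ is an isomorphism. In the graded setting this forces $d=0$, since $HF(V_i,V_i)$ is non-zero and finite dimensional. In the ungraded setting we may take $d=0$.

\step{4}{The quotient.} Let $\mathcal N\subset D^\pi\A$ be the subcategory split-generated by the cones of the $e_i$. The functor $\partial$ vanishes on $\mathcal N$, so it descends to $\mathcal Q=D^\pi\A/\mathcal N$.

Fix $j\in I$ and put $j_0=j$, $j_{s+1}=j_s^+$. The $e_i$ form a direct system $\Delta_{j_0}\to\Delta_{j_1}\to\cdots$ whose maps become invertible in $\mathcal Q$. For $X\in D^\pi\A$ we obtain maps
\begin{equation}\label{eq:colim}
\varinjlim_s\Hom_\A(X,\Delta_{j_s})\longrightarrow\Hom_{\mathcal Q}(X,\Delta_j)\longrightarrow\Hom(\partial X,V_j).
\end{equation}
The object $X$ involves only finitely many $\Delta_i$. Therefore the composition in \eqref{eq:colim} is an isomorphism, by \eqref{eq:cof} and \eqref{eq:star}.

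We claim that the first map is onto. A morphism $X\to\Delta_j$ in $\mathcal Q$ has the form $w^{-1}f$, with $f:X\to Y$ and with $w:\Delta_j\to Y$ a morphism whose cone lies in $\mathcal N$. The map $\partial w$ is invertible. Applying the isomorphism just proved to $Y$ and to $\Delta_j$, we find $s$ and $g:Y\to\Delta_{j_s}$ such that $gw$ is the structure map $\Delta_j\to\Delta_{j_s}$. Then $w^{-1}f$ is the image of $gf$, as claimed.

It follows that both maps in \eqref{eq:colim} are isomorphisms. The $\Delta_j$ split-generate, so $\partial:\mathcal Q\to\langle V_b\rangle$ is fully faithful. Its image split-generates by definition. In particular $\ker\partial=\mathcal N$. By Steps 1--3,
$$\mathcal N\ \subset\ \iota^*D^\pi\fuk(E)\ \subset\ \ker\partial,$$
so these three subcategories coincide. This proves both assertions of the theorem. \qed

\subsection{Proof of Theorem~\ref{t:main}}\label{sb:proof}
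Let $P$ be an enlargement of $P_1$. We call a countable family of spheres $(S_\alpha)$ in $P$ \emph{complete} if:
\begin{itemize}
\item[a.] the $S_\alpha$ split-generate $D^\pi\fuk(P)$;
\item[b.] after a cell is attached to $P$ along each $S_\alpha$, the inclusion of $P_1$ becomes a homotopy equivalence.
\end{itemize}

\step{1}{Construction of $M_\infty$.} Repeated use of Theorem~\ref{t:GP} gives Weinstein domains $M(p)$ of dimension $2p$, for $0\leq p\leq n$, with $M(n)=M$ and $M(p)=|M(p-1);\mathbf V^p|$. Here $\mathbf V^p$ is a finite list of spheres. We construct an enlargement $W^p$ of each $M(p)$, together with a complete family $\mathbf S^p$.

Let $W^0=M(0)\times\N$, and let $\mathbf S^0$ consist of the pairs $\{(x,a),(x,a+1)\}$. This family is complete.

For $p\geq1$ put $B=\mathbf V^p\sqcup\mathbf S^{p-1}$, with any total order that extends the order of $\mathbf V^p$. Let $W^p$ be the periodic fibration associated to $(W^{p-1},B)$, and let $\mathbf S^p$ be the family of its spheres $\Sigma_i$. By \S\ref{sb:per}, applied to $F=\{1\}\times\mathbf V^p$, this is an enlargement of $M(p)$.

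Condition a holds by Theorem~\ref{t:loc}. To check b, note that $\Sigma_i$ is homotopic to $T_i\cup T_{i^+}$, so a cell attached along it cancels the cell $T_{i^+}$. After all these cancellations we are left with $W^{p-1}\cup\bigcup_bT_{(1,b)}$. By the induction hypothesis, $W^{p-1}$ together with the cells for $b\in\mathbf S^{p-1}$ retracts onto $M(p-1)$. Adding the cells for $b\in\mathbf V^p$ gives $M(p)$.

Put $M_\infty=W^n$ and $(S_\alpha)=\mathbf S^n$. Point i of the theorem follows from completeness.

\step{2}{The spectral sequence.} Put $\mathcal F_p=D^\pi\fuk(W^p)$. For $p\geq1$ let $\mathcal D_p$ be the category $D^\pi\A$ of the fibration $W^p$, and put $\mathcal D_0=\mathcal F_0$. The vanishing cycles of $W^p$ include $\mathbf S^{p-1}$, so they split-generate $\mathcal F_{p-1}$. Theorem~\ref{t:loc} therefore gives exact sequences
\begin{equation}\label{eq:res}
\mathcal F_p\longrightarrow\mathcal D_p\longrightarrow\mathcal F_{p-1},\qquad1\leq p\leq n.
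\end{equation}
Let $X_p=K(\mathcal F_p)[p]$ be the $p$-fold suspension, and put $X_{-1}=0$. By (K1) there are cofiber sequences
$$X_{p-1}\longrightarrow X_p\longrightarrow K(\mathcal D_p)[p].$$
Thus $X_0\to\dots\to X_n$ is a finite filtration of $X_n$. Its spectral sequence converges to $\pi_{p+q}X_n=K_{p+q-n}(\mathcal F_n)$. By \eqref{eq:KA}, its first page is
$$E^1_{p,q}=K_q(\mathcal D_p)=H_p(W^p,W^{p-1};\Z)\otimes K_q(R),$$
where $W^{-1}=\emptyset$ and the summand of $\Delta_i$ corresponds to the cell $T_i$.

\step{3}{The first differential.} Let $L\in\fuk(W^p)$ and consider the functor $C\mapsto C\otimes L$ from perfect $R$-modules to $\mathcal F_p\subset\mathcal D_p$. By Lemma~\ref{l:dec}.i and additivity, it induces the map $x\mapsto\sum_l\chi(C_l)[T_l]\otimes x$ from $K_q(R)$ to $E^1_{p,q}$. By Lemma~\ref{l:dec}.iii this is
\begin{equation}\label{eq:class}
x\longmapsto[L]\otimes x.
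\end{equation}
The same formula is clear for $p=0$.

The differential $d^1$ is induced by $\mathcal D_p\to\mathcal F_{p-1}\to\mathcal D_{p-1}$, and the first functor takes $\Delta_i$ to $V_i$. By \eqref{eq:class}, $d^1([T_i]\otimes x)=[V_i]\otimes x$, up to a sign that depends only on $p$. So $(E^1_{*,q},d^1)$ is the cellular chain complex of $M_\infty$ with coefficients in $K_q(R)$. This proves ii. Point iii is the case $p=n$, $q=0$ of \eqref{eq:class}. \qed

\begin{rem}
The argument applies to any invariant that takes exact sequences to cofiber sequences and commutes with increasing unions. For Hochschild homology over $k$, in the graded setting, the spectral sequence has a single row. It gives $HH_i(\fuk(M_\infty))\cong H_{n+i}(M_\infty;k)$.
\end{rem}

\section{Main consequences}\label{s:cons}

By Theorem~\ref{t:main}, the kernel of the edge morphism has a finite filtration by subquotients of the groups
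\begin{equation}\label{eq:ker}
H_{n-q}(M;K_q(R)),\qquad1\leq q\leq n.
\end{equation}
Its cokernel has a finite filtration by subquotients of the groups $H_{n-q-1}(M;K_q(R))$, $q\geq1$, which receive the differentials from $E_{n,0}$. We may write $M$ in place of $M_\infty$ here because the two have the same homology in degrees below $n$.

\subsection{Fields of positive characteristic}
\begin{proof}[Proof of Corollary~\ref{c:char}]
If $k$ is finite, then by (K3) the groups just listed are finite, of order prime to $\ell$. This proves the second assertion. Moreover, after tensoring with $\Q$ only the row $q=0$ remains, so $\pi_*X_n\otimes\Q=H_*(M_\infty;\Q)$.

Now let $k$ be any field of characteristic $\ell$, and indicate the field in the notation. Extension of scalars maps the sequences \eqref{eq:res} over $\F_\ell$ to those over $k$. Hence it induces compatible maps $X_p(\F_\ell)\wedge K(k)\to X_p(k)$. On the filtration quotients these are sums of suspensions of the product $K(\F_\ell)\wedge K(k)\to K(k)$, which is a rational equivalence by (K3). So $X_n(\F_\ell)\wedge K(k)\to X_n(k)$ is a rational equivalence, and the first assertion follows.
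\end{proof}

\subsection{The kernel of $\Theta$}

\begin{lem}\label{l:finite}
For $R=\Z_2[u^{\pm1}]$ the groups $K_q(R)$, $q\geq1$, are finite.
\end{lem}

\begin{proof}
They are killed by $2$, so it suffices to show that they are finitely generated. Let $A=\Z_2[u]$. The category of perfect $R$-modules is the quotient of that of perfect $A$-modules by the modules with finite dimensional homology. The latter carry a bounded $t$-structure whose heart consists of finite dimensional vector spaces. The theorem of the heart \cite{Ba} gives exact sequences $K_q(A)\to K_q(R)\to K_{q-1}(\Z_2)$ for $q\geq1$.

The algebra $A$ is the tensor algebra on one generator of degree $1$. By \cite{LM1,LM2}, its reduced $K$-theory is the suspension of the limit of a tower whose $j$-th layer, $j\geq1$, is the homotopy orbit spectrum of an action of $\Z/j$ on $THH(\Z_2)[j]$. This layer is $(j-1)$-connected and has finite homotopy groups. Together with (K3), this shows that $K_q(A)$ is finite for $q\geq1$.
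\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:theta}]
By (K2) we may replace $K_0D\fuk(M_\infty)$ by $K_0D^\pi\fuk(M_\infty)$. The composition of $\Theta_\infty$ with the edge morphism is the mod $2$ homology class, and $H_n(M;\Z_2)$ injects into $H_n(M_\infty;\Z_2)$. The kernel of the edge morphism is finite, by \eqref{eq:ker} and Lemma~\ref{l:finite}. This proves i.

For ii, suppose first that $\Theta(\sum L_i)=0$ in a domain $M'$ obtained from $M$ by attaching handles. Theorem~\ref{t:main}, applied to $M'$, shows that $\sum[L_i]=0$ in $H_n(M';\Z_2)$. The handles have index at most $n$, so the same relation holds in $M$.

Conversely, suppose that $\sum[L_i]=0$ mod $2$. Choose gradings on the $L_i$, and let $\Gamma$ be the group $K_0D^\pi\fuk(M_\infty)$ in the graded setting over $\Z_2$. By Corollary~\ref{c:char}, the map $\Gamma\to H_n(M_\infty;\Z)$ has kernel and cokernel of odd order. Hence
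$$\Gamma/2\Gamma\ \cong\ H_n(M_\infty;\Z)\otimes\Z_2\ \subset\ H_n(M_\infty;\Z_2),$$
and the class of $\sum L_i$ lies in $2\Gamma$. Forgetting gradings maps $\Gamma$ to the ungraded Grothendieck group, which is killed by $2$. Thus $\Theta_\infty(\sum L_i)=0$. This relation involves finitely many Lagrangians, so it holds in a finite stage of $M_\infty$.
\end{proof}

\section{Examples}\label{s:ex}

\subsection{Milnor fibers}\label{sb:milnor}
We recall the inductive description of $F^p_d$ from \cite[\S\S2--3]{FU}. The fiber $F^0_d$ is the set $\{1,\dots,d\}$, and the pairs $\{a,a+1\}$ form a distinguished basis $B^0_d$ of vanishing cycles. For $p\geq1$, $F^p_d$ is the total space of a Lefschetz fibration with fiber $F^{p-1}_d$ whose vanishing cycles are the list $B^{p-1}_d$ repeated $d$ times. The matching spheres $\Sigma_{(a,b)}$, with $1\leq a<d$ and $b\in B^{p-1}_d$, form a distinguished basis $B_d^p$ when ordered first by $b$ and then by decreasing $a$.

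These orders are compatible as $d$ increases. We obtain embeddings $F^p_d\subset F^p_{d+1}$, and $F^p_\infty$ is their union. It is the manifold $W^p$ of \S\ref{sb:proof} in the case where all the $M(p)$ are balls, all the lists $\mathbf V^p$ are empty, and $\mathbf S^p=\bigcup_dB^p_d$. We use the grading given by that construction, which for $n\geq2$ is the only one. The vanishing cycles in Corollary~\ref{c:milnor} are the spheres of $\mathbf S^n$. By Theorem~\ref{t:triangle}, any other distinguished bases generate the same subcategory.

\begin{proof}[Proof of Corollary~\ref{c:milnor}]
The second page has two non-zero columns, namely $E^2_{0,q}=K_q(k)$ and $E^2_{n,q}=\bigoplus_\alpha[S_\alpha]\otimes K_q(k)$. By \eqref{eq:class}, the functors $C\mapsto C\otimes S_\alpha$ induce a right inverse of the edge morphism $K_q(\mathcal F_n)\to E^2_{n,q}$. Hence all the higher differentials vanish and the extensions split. This gives the formula.

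The last assertion is (K2), applied to the triangulated subcategory generated by the $S_\alpha$.
\end{proof}

\subsection{Cotangent bundles of aspherical manifolds}
Let $Q$ be as in Corollary~\ref{c:asph} and put $G=\pi_1(Q)$. By completeness $G=\pi_1(M_\infty)$, so each local system $\rho$ extends to $M_\infty$. Tensoring with $\rho$ is an exact functor that takes each $S_\alpha$ to a sum of copies of itself. It therefore preserves $\mathcal F_n$, and $(Q,\rho)=\rho\otimes Q$ is an object of $\mathcal F_n$.

\begin{proof}[Proof of Corollary~\ref{c:asph}]
The idea is to define a cap product on $X_n$ by means of the universal cover.

\step{1}{Lifting the filtration.} Restrict the universal cover of $M_\infty$ to each $W^p$, and extend it $\sigma$-invariantly to the double of $W^p$. The thimbles lift to these covers, and so do their boundaries, their doubles, and the spheres in all the families $\mathbf S^p$.

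If two Lagrangians are equipped with lifts, then each generator of their Floer complex determines an element of $G$, and the $A_\infty$-operations multiply these elements. Define categories $\widehat{\mathcal F}_p$ and $\widehat{\mathcal D}_p$ as before, taking as objects Lagrangians with lifts, and keeping only the generators labelled by $1\in G$. The group $G$ acts on these categories by changing the lifts. A Floer complex downstairs is the direct sum of the complexes upstairs, taken over all the translates of one of the two lifts.

The proof of Theorem~\ref{t:loc} applies to these categories. Indeed, Proposition~\ref{p:dir} and the algebraic constructions respect the labels. The geometry of \S\ref{sb:match} was used there only to show that certain morphism spaces vanish or have rank one, and this can be checked downstairs. We obtain $G$-equivariant exact sequences $\widehat{\mathcal F}_p\to\widehat{\mathcal D}_p\to\widehat{\mathcal F}_{p-1}$ that map to \eqref{eq:res}.

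Thus $\widehat X=K(\widehat{\mathcal F}_n)[n]$ is a filtered $\K$-module with an action of $G$, and its $p$-th filtration quotient is a sum of copies of $G_+\wedge\K[p]$, one for each $p$-cell of $M_\infty$. Comparing filtration quotients, we see that the natural map $\widehat X_{hG}\to X_n$ is an equivalence.

Moreover, the $p$-th filtration quotient of $\widehat X\wedge_\K H\Z$ is a free $\Z[G]$-module placed in degree $p$. So $\widehat X\wedge_\K H\Z$ is equivalent to the chain complex formed by these modules. The Picard--Lefschetz formula, with intersection numbers in $\Z[G]$, identifies its differential as in Lemma~\ref{l:dec}.iii. It is the cellular chain complex of the universal cover of $M_\infty$.

\step{2}{Poincar\'e duality.} Since $Q\simeq BG$, the function spectrum $\K^Q=\K^{hG}$ acts on $\widehat X$ by equivariant maps. Hence it acts on $\widehat X_{hG}=X_n$. We denote this action by $\cap$. The zero section and the spheres $S_\alpha$ define classes in $\pi_nX_n$, and we obtain a map of $\K$-modules
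$$\phi:\Big(\K^Q\vee\bigvee_\alpha\K\Big)[n]\longrightarrow X_n,$$
given on the first summand by $y\mapsto y\cap[Q]$. By Step 1, the map induced by $\phi\wedge_\K H\Z$ on homotopy groups is
$$H^{n-*}(Q;\Z)\oplus\bigoplus_\alpha\Z[S_\alpha]\longrightarrow H_*(M_\infty;\Z),$$
where the first component is the ordinary cap product with the fundamental class. This is an isomorphism, by Poincar\'e duality and Theorem~\ref{t:main}.i. The cone of $\phi$ is bounded below, and $\K$ is connective with $\pi_0\K=\Z$. The lowest non-zero homotopy group of this cone would therefore survive the base change to $H\Z$. So $\phi$ is an equivalence, and $\pi_n\phi$ is the isomorphism in the statement.

\step{3}{Local systems.} Let $\rho$ have rank $r$. The functor $\rho\otimes-$ on $\mathcal F_n$ is induced by the functor $k^r\otimes-$ on $\widehat{\mathcal F}_n$, made $G$-equivariant by means of $\rho$. The $\K$-module structure of $\widehat X$ comes from tensoring with vector spaces, so this equivariant functor acts on $\widehat X$ as the element $[\rho]\in\pi_0\K^{hG}$. Passing to homotopy orbits gives $[\rho\otimes Q]=[\rho]\cap[Q]=\phi([\rho])$.
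\end{proof}

\begin{thebibliography}{BGT2}

\bibitem[Ab]{Ab} M.~Abouzaid. On the Fukaya categories of higher genus surfaces. \emph{Adv. Math.} 217 (2008).

\bibitem[Ba]{Ba} C.~Barwick. On exact $\infty$-categories and the theorem of the heart. \emph{Compos. Math.} 151 (2015).

\bibitem[BC1]{BC1} P.~Biran and O.~Cornea. Lagrangian cobordism and Fukaya categories. \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem[BC2]{BC2} P.~Biran and O.~Cornea. Lagrangian cobordism in Lefschetz fibrations. arXiv:1504.00922.

\bibitem[BGT1]{BGT1} A.~Blumberg, D.~Gepner and G.~Tabuada. A universal characterization of higher algebraic $K$-theory. \emph{Geom. Topol.} 17 (2013).

\bibitem[BGT2]{BGT2} A.~Blumberg, D.~Gepner and G.~Tabuada. Uniqueness of the multiplicative cyclotomic trace. \emph{Adv. Math.} 260 (2014).

\bibitem[Bo]{Bo} V.~Bosshard. A note on the Lagrangian cobordism group of Weinstein sectors. arXiv:2308.14394.

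\bibitem[CDW]{CDW} M.~Christ, T.~Dyckerhoff and T.~Walde. Complexes of stable $\infty$-categories. arXiv:2301.02606.

\bibitem[DW]{DW} B.~Dayton and C.~Weibel. $K$-theory of hyperplanes. \emph{Trans. Amer. Math. Soc.} 257 (1980).

\bibitem[FSS]{FSS} K.~Fukaya, P.~Seidel and I.~Smith. The symplectic geometry of cotangent bundles from a categorical viewpoint. arXiv:0705.3450.

\bibitem[FU]{FU} M.~Futaki and K.~Ueda. Homological mirror symmetry for Brieskorn--Pham singularities. \emph{Selecta Math.} 17 (2011). arXiv:0912.0316.

\bibitem[GPS]{GPS} S.~Ganatra, J.~Pardon and V.~Shende. Covariantly functorial wrapped Floer theory on Liouville sectors. \emph{Publ. Math. IH\'ES} 131 (2020).

\bibitem[GP]{GP} E.~Giroux and J.~Pardon. Existence of Lefschetz fibrations on Stein and Weinstein domains. \emph{Geom. Topol.} 21 (2017).

\bibitem[Gr]{Gr} D.~Grayson. Algebraic $K$-theory via binary complexes. \emph{J. Amer. Math. Soc.} 25 (2012).

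\bibitem[Ha]{Ha} L.~Haug. The Lagrangian cobordism group of $T^2$. \emph{Selecta Math.} 21 (2015).

\bibitem[Ke]{Ke} A.~Keating. Dehn twists and free subgroups of symplectic mapping class groups. \emph{J. Topol.} 7 (2014).

\bibitem[La]{La} O.~Lazarev. Geometric and algebraic presentations of Weinstein domains. arXiv:1910.01101.

\bibitem[LM1]{LM1} A.~Lindenstrauss and R.~McCarthy. On the Taylor tower of relative $K$-theory. \emph{Geom. Topol.} 16 (2012).

\bibitem[LM2]{LM2} A.~Lindenstrauss and R.~McCarthy. On the algebraic $K$-theory of formal power series. \emph{J. K-Theory} 10 (2012).

\bibitem[MB]{MB} \'A.~Mu\~niz-Brea. Lagrangian cobordisms and $K$-theory of symplectic bielliptic surfaces. arXiv:2403.17098.

\bibitem[Qu]{Qu} D.~Quillen. On the cohomology and $K$-theory of the general linear groups over a finite field. \emph{Ann. of Math.} 96 (1972).

\bibitem[Sch]{Sch} M.~Schlichting. Negative $K$-theory of derived categories. \emph{Math. Z.} 253 (2006).

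\bibitem[Se1]{Se1} P.~Seidel. \emph{Fukaya categories and Picard--Lefschetz theory}. European Mathematical Society, 2008.

\bibitem[Se2]{Se2} P.~Seidel. Suspending Lefschetz fibrations, with an application to local mirror symmetry. \emph{Comm. Math. Phys.} 297 (2010).

\bibitem[SS]{SS} N.~Sheridan and I.~Smith. Lagrangian cobordism and tropical curves. arXiv:1805.07924.

\bibitem[Th]{Th} R.~Thomason. The classification of triangulated subcategories. \emph{Compos. Math.} 105 (1997).

\bibitem[Tr]{Tr} D.~Treumann. Complex $K$-theory of mirror pairs. arXiv:1909.03018.

\end{thebibliography}

\end{document}
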